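\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ac}{\mathrm{ac}}
\newcommand{\dbar}{\overline{\partial}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\nd}{nd}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Numerical Bogomolov sheaves and special manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
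Let $L$ be a pseudo-effective invertible subsheaf of $\Omega_X^p$ on a
projective manifold of dimension $n$, and let $A$ be ample.
By testing solutions of Monge-Amp\`ere equations against a closed current
attached to $L$, we show that the volume of $L+\ep A$ is $O(\ep^{n-p})$.
It is even $O(\ep^{n-p+1})$, unless $X$ fibers over an orbifold whose
canonical class is pseudo-effective and positive on all covering families of
curves. Granting good minimal models for klt pairs, this answers in every
degree $p$ a question of Campana: special manifolds are characterized by
numerical dimensions.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with Campana's question whether the Kodaira dimension can be
replaced by the numerical dimension in the definition of special manifolds
(see \cite{PRT}). Our main result reads as follows.

\begin{thm}\label{main}
Let $X$ be a complex projective manifold of dimension $n$ with an ample
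divisor $A$. Let $L\subset\Omega_X^p$ be a pseudo-effective invertible
subsheaf, where $1\le p\le n$.

{\rm (1)} One has $\vol(L+\ep A)=O(\ep^{n-p})$ as $\ep\to0^+$.

{\rm (2)} Assume that $\vol(L+\ep A)$ is not $O(\ep^{n-p+1})$.
Then there is a rational fibration $f:X\dashrightarrow Z$ with $\dim Z\ge p$,
such that $L$ is generically contained in $f^*\Omega_Z^p$, and whose orbifold
base $(Z,\Delta)$ is a log smooth klt pair with the following property:
$K_Z+\Delta$ is pseudo-effective, and has positive degree on every covering
family of curves.

{\rm (3)} If the pair $(Z,\Delta)$ in {\rm (2)} has a good minimal model,
then $K_Z+\Delta$ is big and $X$ is not special.
\end{thm}

By Bogomolov \cite{Bog}, an invertible subsheaf $L\subset\Omega_X^p$ has
Kodaira dimension $\kappa(L)\le p$. It is called a {\it Bogomolov sheaf} if
$\kappa(L)=p\ge1$, and $X$ is called {\it special} if it carries no Bogomolov
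sheaf \cite{C}. The orbifold base is recalled in \S\ref{setup}. We write
$\nd(L)$ for the numerical dimension in the sense of Boucksom, and we consider
the statement
\begin{itemize}
\item[(GM$_n$)] every projective log smooth klt pair $(Z,\Delta)$ of dimension
at most $n$, with rational coefficients and with $K_Z+\Delta$
pseudo-effective, has a good minimal model.
\end{itemize}

\begin{cor}\label{char}
Assume {\rm (GM$_n$)}. A projective manifold $X$ of dimension $n$ is special
if and only if one of the following conditions holds for all $p\ge1$ and all
pseudo-effective invertible subsheaves $L\subset\Omega_X^p$; in that case all
three hold.

{\rm (a)} $\nd(L)\le p-1$.

{\rm (b)} $h^0(X,kL+B)=O(k^{p-1})$ for every divisor $B$.

{\rm (c)} $\vol(L+\ep A)=O(\ep^{n-p+1})$.
\end{cor}

Condition (a) is the one in Campana's question. The closest earlier work is
due to Pereira, Rousseau and Touzet \cite{PRT}, who settled the case $p=1$
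without any hypothesis on minimal models. They rely on Touzet's uniformization
of foliations of codimension one with pseudo-effective conormal bundle
\cite{T1}\,\cite{T2}. In higher codimension, there are results on foliations
which are given together with a transverse K\"ahler metric of negative Ricci
curvature, see Claudon-Touzet \cite{CT}. We need no transverse metric, and we
put no condition on singularities.

The question cannot be answered by proving $\kappa(L)=\nd(L)$. On an
irreducible compact quotient of the bidisc, the conormal bundles of the two
tautological foliations have $\nd=1$ and $\kappa=-\infty$. Hence one has to
find a Bogomolov sheaf of another degree, namely $\dim Z$.

Let us state clearly where we stop. Theorem \ref{main} holds as it stands in
every dimension, but our answer to Campana's question is conditional: we were
not able to deduce the bigness of $K_Z+\Delta$ without a good minimal model.
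The statement (GM$_3$) is classical \cite{KMM}. For $n\ge4$ we take (GM$_n$)
as a hypothesis, and it is applied to the single pair $(Z,\Delta)$. Nor do we
obtain an analogue of Touzet's uniformization.

Here is an outline of the proof. By an argument of Demailly \cite{D3}, the
twisted form which defines $L\subset\Omega^p_X$ is parallel for every
semi-positive singular metric on $L$. This gives a closed positive current of
bidimension $(1,1)$ on which $L$ has degree zero. Therefore every positive
current in the class $L+\ep A$ is of size $\ep$, on average, in $n-p$
directions. We apply this to currents whose Monge-Amp\`ere mass is evenly
spread over $X$, so that each direction costs a factor $\ep$ in the volume.
In case (2) these directions form a foliation, and $Z$ is the quotient by its
algebraic part, as in \cite{PRT}. We show that $L$ descends to a class on $Z$
which is dominated by $K_Z+\Delta$. A covering family of curves of degree zero
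would then provide one direction too many.

Theorem \ref{main}\,(1) belongs to a series of numerical versions of
Bogomolov's theorem. The inequality $\nd(L)\le p$ is due to Mourougane
\cite{M} for nef $L$, and to Boucksom \cite{Bo2} in general. Lesieutre
\cite{Le} has shown that $\nd$ does not control the growth of $h^0(kL+B)$, by
which Nakayama \cite{N} defines his numerical dimension $\kappa_\sigma$.
Our estimate does control this growth, and gives $\kappa_\sigma(L)\le p$
(Corollary \ref{bog}). For the same reason, (b) and (c) are not formal
consequences of (a).

\section{Preliminaries}

\subsection{Volumes and positive currents}

Let $Y$ be a projective manifold of dimension $d$, with an ample divisor $A$,
a K\"ahler form $\omega$, and a smooth volume form $dV$ of total mass one. We
put $dd^c=(i/2\pi)\partial\dbar$. For a pseudo-effective $\Q$-divisor $D$, the
integer $\nd(D)$ is the largest $j$ for which the positive product
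$\langle D^j\rangle$ is non-zero. One has $\kappa(D)\le\nd(D)$, and the
monotonicity of positive products gives
\begin{equation}\label{ndvol}
 \vol(D+\ep A)\ \ge\ \ep^{d-j}\,\langle D^j\rangle\cdot A^{d-j},
\end{equation}
see \cite[\S3]{BDPP}. As the volume is continuous, we only consider rational
$\ep\in(0,1]$.

The absolutely continuous part of a positive current $T$ is denoted by
$T_\ac$. We use the following regularization theorem of Demailly \cite{D1}
(see also \cite[\S2]{Bo1}).

\begin{thm}\label{reg}
Let $T=\theta+dd^cu$ be a closed positive $(1,1)$-current on $Y$, with
$\theta$ smooth. Then there are smooth functions $u_k$ decreasing to $u$, and
a constant $C$, such that $\theta+dd^cu_k\ge-C\omega$ for all $k$ and
$\theta+dd^cu_k\to T_\ac$ almost everywhere.
\end{thm}

\begin{cor}\label{fatou}
Let $\Phi$ be a closed positive $(d-1,d-1)$-current on $Y$ with bounded
measurable coefficients. Then $\int_YT_\ac\wedge\Phi\le\{T\}\cdot\{\Phi\}$ for
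every closed positive $(1,1)$-current $T$.
\end{cor}

\begin{proof}
The forms $(\theta+dd^cu_k)\wedge\Phi$ are uniformly bounded from below, and
have integral $\{T\}\cdot\{\Phi\}$. Apply Fatou's lemma.
\end{proof}

The next lemma is a weak form of Boucksom's singular Calabi-Yau theorem
\cite{Bo1}.

\begin{lem}\label{MA}
Let $D$ be a big $\Q$-divisor on $Y$. Then $c_1(D)$ contains a closed positive
current $T$ with $T_\ac^d\ge\frac14\vol(D)\,dV$ almost everywhere.
\end{lem}

\begin{proof}
By Fujita's approximation \cite[11.4.4]{La}, there is a birational morphism
$\nu:Y'\to Y$ of projective manifolds with $\nu^*D\equiv H+E$, where $H$ is an
ample and $E$ an effective $\Q$-divisor, and $H^d\ge\frac12\vol(D)$. Take a
smooth volume form $dV'\ge\nu^*dV$ on $Y'$ of total mass $2$. By Yau's theorem
\cite{Y}, there is a K\"ahler form $\beta\in c_1(H)$ with
$\beta^d=\frac12H^d\,dV'$. We take $T=\nu_*(\beta+[E])$.
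\end{proof}

A {\it covering family of curves} on $Y$ is a diagram
$S\stackrel{q}{\longleftarrow}W\stackrel{e}{\longrightarrow}Y$ of surjective
morphisms of projective manifolds, where $e$ is generically finite and a
general fiber $C$ of $q$ is a connected curve. We write $D\cdot C$ for
$e^*D\cdot C$. Every algebraic family of irreducible curves which sweeps out a
dense subset of $Y$ gives such a diagram, after cutting down its parameter
space and resolving singularities.

\subsection{Foliations}

A foliation on $Y$ is a saturated subsheaf $\cF\subset T_Y$ closed under the
Lie bracket. Its canonical class is $K_\cF=-c_1(\cF)$. It is {\it purely
transcendental} if no algebraic subvariety of positive dimension through a
very general point is tangent to it. A {\it rational fibration} is a dominant
rational map with irreducible general fiber. We need three known results.

\begin{thm}\label{fol}
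{\rm (1)} \cite{D3} Let $L$ be a pseudo-effective line bundle, and let
$0\ne\sigma\in H^0(Y,\Omega_Y^p\otimes L^{-1})$. Then the vector fields whose
contraction with $\sigma$ vanishes form a foliation.

{\rm (2)} \cite[\S2]{LPT} Every foliation on $Y$ is the pull-back of a purely
transcendental foliation by a rational fibration.

{\rm (3)} \cite{CP} If $K_\cF$ is not pseudo-effective, then a general point
lies on a rational curve tangent to $\cF$. In particular, a purely
transcendental foliation has pseudo-effective canonical class.
\end{thm}

\subsection{Set up}\label{setup}

We fix $X$ and $A$ as in Theorem \ref{main}, and distinguish two settings.

(I) A twisted form. We are given a pseudo-effective line bundle $L$ and a
non-zero $\sigma\in H^0(X,\Omega_X^p\otimes L^{-1})$. Let
$\cN\subset\Omega_X^1$ be the kernel of $\xi\mapsto\xi\wedge\sigma$, let $r$
be its rank, and let $\cF\subset T_X$ be its annihilator. At a general point,
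$\sigma$ is divisible by the exterior product of a basis of $\cN$. Hence
$r\le p$. If $r=p$, then $\sigma$ generically spans $\bigwedge^p\cN$, and
$\cF$ is the foliation of Theorem \ref{fol}\,(1).

(II) A rational fibration $X\dashrightarrow Z$, with $z=\dim Z\ge1$. Let
$\bar X$ be the normalization of its graph. By flattening \cite{RG} and
resolution of singularities, we may take $Z$ to be a projective manifold such
that all fibers of $\bar X\to Z$ have dimension $n-z$, and such that this map
is flat with reduced fibers outside a simple normal crossing divisor of $Z$.
Let $X'\to\bar X$ be a resolution, with induced morphisms
$$
 \pi:X'\longrightarrow X,\qquad f:X'\longrightarrow Z.
$$
The fibers of $f$ are connected. A prime divisor $E\subset X'$ is
{\it horizontal} if $f(E)=Z$, it {\it lies over} a prime divisor $P\subset Z$
if $f(E)=P$, and otherwise it is {\it $f$-exceptional}. The $f$-exceptional
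divisors are contracted in $\bar X$, and hence also in $X$. For $E$ over $P$,
let $m_E$ be its coefficient in $f^*P$, and let $m_P$ be the least of these
numbers. The {\it orbifold base} \cite{C} is the pair $(Z,\Delta)$, where
$$
 \Delta=\sum_P\,(1-1/m_P)\,P.
$$
It is log smooth and klt.

Setting (I) is used in \S4, setting (II) in \S5, and both are used in \S6.

\section{Null vector fields}

Let $Y$, $A$ and $dV$ be as in \S2.1, and let $D$ be a pseudo-effective
$\Q$-divisor on $Y$. For a semi-positive $(1,1)$-form $\gamma$ and a tangent
vector $v$ of type $(1,0)$, we put $\gamma[v]=-i\gamma(v,\bar v)\ge0$.

\subsection{The volume estimate}

\begin{dfn}\label{null}
A holomorphic vector field $v$ on a Euclidean open subset $U\subset Y$ is
{\it null for $(D,A)$}, if there are a measurable function $w$ on $U$,
positive almost everywhere, and a constant $C$, such that
$$
 \int_UT_\ac[v]\,w\,dV\le C\ep
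$$
for every $\ep$ and every closed positive current $T\in c_1(D+\ep A)$.
\end{dfn}

The set $U$ may be arbitrarily small, and no integrability condition is
imposed on the vector fields below. The device of bounding a volume by traces
of a solution of a Monge-Amp\`ere equation goes back to Demailly
\cite[\S5]{D2}.

\begin{prop}\label{volume}
Assume that on a non-empty open subset of $Y$ there are $s$ pointwise linearly
independent vector fields which are null for $(D,A)$. Then
$\vol(D+\ep A)=O(\ep^s)$.
\end{prop}

\begin{proof}
After shrinking the open subset, we complete these vector fields
$v_1,\dots,v_s$ to a frame $v_1,\dots,v_d$. We choose in it a compact subset
$K$ of positive measure on which the $s$ functions $w$ of Definition
\ref{null} have a positive lower bound. Let $T\in c_1(D+\ep A)$ be given by
Lemma \ref{MA}. With constants independent of $\ep$, we have
$\int_KT_\ac[v_j]\,dV\le C_1\ep$ for $j\le s$, and
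$$
 \int_KT_\ac[v_j]\,dV\le C_2\int_YT\wedge\omega^{d-1}\le C_3
 \qquad\text{for }j>s.
$$
Hadamard's inequality for semi-positive Hermitian matrices gives
$$
 \tfrac14\vol(D+\ep A)\le T_\ac^d/dV\le C_4\prod_{j=1}^dT_\ac[v_j]
$$
almost everywhere on $K$. We take $d$-th roots, integrate over $K$, and use
H\"older's inequality. This yields
$$
 \vol(D+\ep A)^{1/d}\int_KdV
 \le C_5\prod_{j=1}^d\Big(\int_KT_\ac[v_j]\,dV\Big)^{1/d}\le C_6\,\ep^{s/d},
$$
which is our assertion.
\end{proof}

\subsection{Growth of sections}

\begin{lem}\label{sections}
Let $D$ be an integral divisor with $\vol(D+\ep A)=O(\ep^s)$, where $s\le d$.
Then $h^0(Y,kD+B)=O(k^{d-s})$ for every divisor $B$.
\end{lem}

\begin{proof}
We may take $A$ very ample. Suppose $h^0(kD+B)>0$. Then $|kD+B+A|$ maps $Y$
birationally onto a non-degenerate subvariety of a projective space. The
degree of this subvariety is at least $h^0(kD+B+A)-d$, and at most
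$\vol(kD+B+A)$. We fix an integer $c>0$ such that $cA-B-A$ is ample. Then
$$
 h^0(kD+B)\le d+\vol(kD+cA)=d+k^d\vol\big(D+(c/k)A\big)=O(k^{d-s}).
$$
\end{proof}

\section{The closed current of a twisted form}

We are in the setting \S\ref{setup}.I, and we assume $p<n$ until Corollary
\ref{bog}. Let $\omega$ be a K\"ahler form on $X$.

\subsection{Construction of the current}

\begin{notation}
We fix a smooth metric on $L$, with local weights $\varphi$ and Chern form
$\theta=dd^c\varphi$. Locally $\sigma$ is a holomorphic $p$-form. For a
function $u$ on $X$, the expression
$$
 \mu_u=i^{p^2}e^{\varphi+u}\,\sigma\wedge\bar\sigma
$$
defines a global semi-positive $(p,p)$-form. For smooth $u$ we put
$\partial_u\sigma=\partial\sigma+\partial(\varphi+u)\wedge\sigma$. This is an
$L^{-1}$-valued $(p+1,0)$-form. On such forms we have the positive definite
inner product
$$
 (\alpha,\beta)_u=\int_Xi^{(p+1)^2}e^{\varphi+u}\,
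 \alpha\wedge\bar\beta\wedge\omega^{n-p-1}.
$$
\end{notation}

The following lemma comes out of Demailly's proof of Theorem \ref{fol}\,(1).
We repeat his argument in the form that we need.

\begin{lem}[cf.\ \cite{D3}]\label{closed}
Let $u$ be a quasi-plurisubharmonic function with $\theta+dd^cu\ge0$. Then
$\Phi=\mu_u\wedge\omega^{n-p-1}$ is a closed positive current with bounded
coefficients, and $c_1(L)\cdot\{\Phi\}=0$.
\end{lem}

\begin{proof}
Let $a$ and $b$ be smooth real functions. We apply Stokes' theorem to the
global $(n,n-1)$-form
$i^{p^2+1}e^{\varphi+a}\,\partial_b\sigma\wedge\bar\sigma\wedge\omega^{n-p-1}$.
Since
$$
 i\,\dbar\partial_b\sigma=-2\pi(\theta+dd^cb)\wedge\sigma,\qquad
 \dbar(e^{\varphi+a}\bar\sigma)=e^{\varphi+a}\,\overline{\partial_a\sigma},
$$
and $(-1)^{p+1}i^{p^2+1}=-i^{(p+1)^2}$, we obtain
\begin{equation}\label{stokes}
 2\pi\int_X(\theta+dd^cb)\wedge\mu_a\wedge\omega^{n-p-1}
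 =-(\partial_b\sigma,\partial_a\sigma)_a.
\end{equation}

Let $u_k$ be as in Theorem \ref{reg}. The functions $e^{u_k}$ are uniformly
bounded and converge to $e^u$. We first take $a=b=u_k$ in \eqref{stokes}. The
integrands on the left are uniformly bounded from below, and converge almost
everywhere to a non-negative limit. Fatou's lemma shows that
$$
 \|\partial_{u_k}\sigma\|_{u_k}\longrightarrow0.
$$
We have
$\partial\mu_{u_k}=i^{p^2}e^{\varphi+u_k}\partial_{u_k}\sigma\wedge\bar\sigma$,
which tends to $0$ in $L^1$ by the Cauchy-Schwarz inequality. Hence the real
current $\mu_u$ is closed, and so is $\Phi$.

We next take $a=u_k$ and $b=0$ in \eqref{stokes}. The norms
$\|\partial_0\sigma\|_{u_k}$ are bounded, so that the right hand side tends to
$0$. The left hand side tends to $2\pi\int_X\theta\wedge\Phi$.
\end{proof}

\subsection{Positive currents along $\cF$}

Let $X^\circ\subset X$ be the Zariski open subset on which the bundle map
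$\xi\mapsto\xi\wedge\sigma$ has its generic rank $n-r$.

\begin{lem}\label{along}
Let $v$ be a holomorphic section of $\cF$ on an open subset
$U\subset X^\circ$. Then there is a measurable function $w$ on $U$, positive
almost everywhere, such that
$$
 \int_UT_\ac[v]\,w\,dV\le\big(\{T\}-c_1(L)\big)\cdot\{\Phi\}
$$
for every closed positive $(1,1)$-current $T$ on $X$.
\end{lem}

\begin{proof}
A function $u$ as in Lemma \ref{closed} exists, because $L$ is
pseudo-effective. For a covector $\xi$ of type $(1,0)$, the form
$i\xi\wedge\bar\xi\wedge\Phi$ is a positive constant multiple of
$e^u|\xi\wedge\sigma|^2\omega^n$. On $U$ the linear form $\xi\mapsto\xi(v)$
vanishes on the kernel of $\xi\mapsto\xi\wedge\sigma$, and this map has
constant rank. Hence there is a positive continuous function $c$ on $U$ such
that
$$
 \gamma\wedge\Phi\ge c\,e^u\,\gamma[v]\,dV
$$
for $\gamma=i\xi\wedge\bar\xi$, and so for every semi-positive $(1,1)$-form
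$\gamma$. We put $w=ce^u$, and conclude by Corollary \ref{fatou} and Lemma
\ref{closed}.
\end{proof}

\begin{cor}\label{bog}
For $1\le p\le n$, one has $\vol(L+\ep A)=O(\ep^{n-r})$, and
$h^0(X,kL+B)=O(k^r)$ for every divisor $B$.
\end{cor}

\begin{proof}
If $p=n$, then $r=n$ and there is nothing to prove. Otherwise, Lemma
\ref{along} says that the $n-r$ members of a local frame of $\cF$ are null for
$(L,A)$. We apply Proposition \ref{volume} and Lemma \ref{sections}.
\end{proof}

\section{Descent to the base of a fibration}

We are in the setting \S\ref{setup}.II.

\subsection{Orders along the components of a fiber}

The next lemma is an estimate of Izumi type. Its proof by intersection numbers
follows a standard pattern, see for instance \cite{BFJ}.

\begin{lem}\label{izumi}
Let $P\subset Z$ be a prime divisor, and let $E_1,\dots,E_l$ be the prime
divisors over $P$. Then there is a constant $c$ with the following property.
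Let $b\ge1$ be an integer, and let $G\sim b\,\pi^*A$ be a divisor whose
horizontal part is effective. Then the numbers $t_j=\ord_{E_j}(G)/m_{E_j}$
satisfy $|t_i-t_j|\le cb$ for all $i,j$.
\end{lem}

\begin{proof}
If $z=n$, then $l=1$. We assume $z<n$. We take ample divisors $H$ on $X'$ and
$H_Z$ on $Z$, and put
$$
 \Gamma=H^{n-z-1}\cdot(f^*H_Z)^{z-1},\qquad
 q_{ij}=m_{E_i}m_{E_j}\,E_i\cdot E_j\cdot\Gamma.
$$
Let $R$ be a prime divisor which is neither horizontal nor over $P$. Then
$f(R\cap E_i)$ is a proper closed subset of $P$, so that
$R\cdot E_i\cdot\Gamma=0$. We also have $f^*P\cdot E_i\cdot\Gamma=0$, since
$\dim f(E_i)=z-1$. Thus the symmetric matrix $Q=(q_{ij})$ has all row sums
equal to zero.

For $i\ne j$ we have $q_{ij}\ge0$. The inequality is strict if $E_i\cap E_j$
dominates $P$, because this intersection has pure dimension $n-2$. The fiber
of $f$ over a general point of $P$ is connected. Hence the graph whose edges
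are the pairs with $q_{ij}>0$ is connected. By the identity
$\sum q_{ij}x_ix_j=-\sum_{i<j}q_{ij}(x_i-x_j)^2$, the kernel of $Q$ consists
of the constant vectors.

The horizontal part of $G$ has non-negative intersection with
$E_i\cdot\Gamma$. Therefore, with $t=(t_1,\dots,t_l)$,
$$
 (Qt)_i\le m_{E_i}\,G\cdot E_i\cdot\Gamma
 =b\,m_{E_i}\,\pi^*A\cdot E_i\cdot\Gamma.
$$
Since $\sum_i(Qt)_i=0$, the norm of $Qt$ is at most a constant times $b$.
As $Q$ is injective modulo constant vectors, the lemma follows.
\end{proof}

\subsection{The divisor on the base}

The order of a rational form along a prime divisor is the least order of its
coefficients in local coordinates. This defines its divisor.

\begin{notation}\label{LZ}
Let $\tau$ be a non-zero rational $p$-form on $Z$, where $1\le p\le z$.

(1) We put $M'=\dv(f^*\tau)$ and $M=\pi_*M'$. The divisor $M'$ has no
horizontal component, by generic smoothness. Multiplication by $f^*\tau$
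identifies $\cO_X(M)$ with the saturated subsheaf of $\Omega_X^p$ spanned by
$f^*\tau$. Since holomorphic forms pull back to holomorphic forms,
$\pi^*M\le M'$.

(2) We define a $\Q$-divisor on $Z$ by
$$
 M_Z=\sum_P\ell_P\,P,\qquad
 \ell_P=\min\{\ord_E(M')/m_E;\ E\text{ lies over }P\}.
$$
\end{notation}

\begin{prop}\label{descent}
{\rm (1)} $\pi_*f^*M_Z\le M$.

{\rm (2)} $M_Z\le\dv(\tau)+\Delta$, with equality if $p=z$.

{\rm (3)} There is an ample divisor $A'$ on $X'$ such that
$\vol(M+\ep A)\le\vol(f^*M_Z+\ep A')$ for every $\ep$.

{\rm (4)} If $M$ is pseudo-effective, so are $f^*M_Z$ and $M_Z$.
\end{prop}

\begin{proof}
(1) By the definition of $\ell_P$, only $f$-exceptional divisors can have a
negative coefficient in $M'-f^*M_Z$. They are contracted by $\pi$.

(2) Let $E$ lie over $P$. At a general point of $E$ there are coordinates in
which $E=\{x_1=0\}$ and $f(x)=(x_1^{m_E},x_2,\dots,x_z)$. Hence
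$$
 \ord_E(M')\le m_E\ord_P(\tau)+m_E-1,
$$
with equality if $p=z$. We divide by $m_E$ and take the minimum over $E$.

(3) Let $\Sigma$ be the sum of the finitely many prime divisors of $Z$ over
which some component of $M'$ lies. Let $c$ be a positive integer for which
Lemma \ref{izumi} holds at all of them. Let $a,b$ be positive integers with
$aM_Z$ integral, and let $g\ne0$ be a rational function with
$\dv(g)+aM+bA\ge0$ on $X$. On $X'$ we put $G=\dv(g)+b\,\pi^*A$. As
$\pi^*M\le M'$, we have $G+aM'\ge0$. We claim that
\begin{equation}\label{effective}
 G+f^*(aM_Z+cb\,\Sigma)\ge0.
\end{equation}

This is clear along horizontal divisors, and along divisors over
$P\not\subset\Sigma$, because $M'$ has coefficient zero there. Let
$P\subset\Sigma$. For a divisor $E_0$ which attains the minimum $\ell_P$, we
have $\ord_{E_0}(G)/m_{E_0}\ge-a\ell_P$. By Lemma \ref{izumi}, it follows that
$\ord_E(G)/m_E\ge-a\ell_P-cb$ for every $E$ over $P$. Thus \eqref{effective}
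holds along all divisors which are not $f$-exceptional. Now its left hand side
is the pull-back of a Cartier divisor on $\bar X$, and every $f$-exceptional
divisor is contracted in $\bar X$. That Cartier divisor is therefore
effective, which proves \eqref{effective}.

We have shown that
$$
 H^0(X,aM+bA)\subset H^0\big(X',\,af^*M_Z+b(\pi^*A+cf^*\Sigma)\big).
$$
It remains to take an ample $A'$ such that $A'-\pi^*A-cf^*\Sigma$ is
effective, and to let $a\to\infty$ with $b=\ep a$.

(4) By (3), the divisor $f^*M_Z+\ep A'$ is big for every $\ep$. Hence $f^*M_Z$
is pseudo-effective. So is $f_*(f^*M_Z\cdot(A')^{n-z})$, which is a positive
multiple of $M_Z$.
\end{proof}

\begin{cor}[cf.\ \cite{C}]\label{nonspecial}
If $K_Z+\Delta$ is big, then $\Omega_X^z$ contains a Bogomolov sheaf.
\end{cor}

\begin{proof}
We take $p=z$ in Notation \ref{LZ}. Then $M_Z=K_Z+\Delta$ by Proposition
\ref{descent}\,(2). By (1), $H^0(Z,kM_Z)$ injects into $H^0(X,kM)$ for
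sufficiently divisible $k$. Hence $\cO_X(M)\subset\Omega_X^z$ has Kodaira
dimension $z$.
\end{proof}

\section{Covering families, and the proof of Theorem \ref{main}}

Theorem \ref{main}\,(1) is contained in Corollary \ref{bog}, since $r\le p$.
From now on we assume that
\begin{equation}\label{large}
 \vol(L+\ep A)\ \text{ is not }\ O(\ep^{n-p+1}).
\end{equation}

\subsection{Construction of the fibration}

We may replace $L$ by its saturation in $\Omega_X^p$, which is invertible,
pseudo-effective, and satisfies \eqref{large}. Corollary \ref{bog} shows that
$r=p$. Hence $\cF$ is a foliation of codimension $p$, and $L$ is the
determinant of its conormal sheaf.

By Theorem \ref{fol}\,(2), $\cF$ is the pull-back of a purely transcendental
foliation $\cG$ of codimension $p$ by a rational fibration
$X\dashrightarrow Z$. In particular $z\ge p$. We choose models as in
\S\ref{setup}.II. In Notation \ref{LZ}, we take for $\tau$ a rational section
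of the determinant of the conormal sheaf of $\cG$. Then $f^*\tau$ spans $L$
generically, so that
$$
 L\cong\cO_X(M),\qquad K_Z\sim K_\cG+\dv(\tau).
$$

\begin{lem}\label{dominate}
The divisors $M_Z$ and $K_Z+\Delta-M_Z$ are pseudo-effective.
\end{lem}

\begin{proof}
For $M_Z$ this is Proposition \ref{descent}\,(4). The second divisor is
linearly equivalent to $K_\cG+(\dv(\tau)+\Delta-M_Z)$. We apply Theorem
\ref{fol}\,(3) and Proposition \ref{descent}\,(2).
\end{proof}

\subsection{Positivity on covering families}

\begin{prop}\label{positive}
One has $M_Z\cdot C>0$ for every covering family of curves on $Z$.
\end{prop}

\begin{proof}
Let $S\leftarrow W\to Z$ be a covering family with $M_Z\cdot C\le0$. We shall
find $n-p+1$ independent vector fields on an open subset of $X'$ which are
null for $(f^*M_Z,A')$. Throughout, $T$ is a closed positive current in
$c_1(f^*M_Z+\ep A')$.

(i) By Proposition \ref{descent}\,(1), $\pi_*T+[M-\pi_*f^*M_Z]$ is a closed
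positive current on $X$. Its class is $c_1(L)+\ep\,c_1(\pi_*A')$. Where $\pi$
is an isomorphism, its absolutely continuous part is $T_\ac$. Hence, by Lemma
\ref{along}, the $n-p$ members of a frame of $\cF$ near a general point of
$X'$ are null for $(f^*M_Z,A')$. (If $p=n$, this frame is empty.)

(ii) Let $W'$ be a resolution of the component of $W\times_ZX'$ which
dominates $W$. We denote the induced morphisms by
$$
 e':W'\longrightarrow X',\qquad h:W'\longrightarrow W,\qquad
 q':W'\longrightarrow S.
$$
The first one is surjective and generically finite, and $\dim S=z-1$. With
K\"ahler forms $\omega_S$ on $S$ and $\omega'$ on $W'$, we put
$$
 \Psi=(q'^*\omega_S)^{z-1}\wedge(\omega')^{n-z}.
$$
This is a smooth closed positive form of bidegree $(n-1,n-1)$. The
push-forward $h_*(\omega')^{n-z}$ is a positive constant. By the projection
formula, $e'^*f^*M_Z\cdot\{\Psi\}$ is therefore a positive multiple of
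$M_Z\cdot C$, and so it is at most zero. Corollary \ref{fatou} gives
\begin{equation}\label{curve}
 \int_{W'}(e'^*T)_\ac\wedge\Psi\ \le\ \ep\;e'^*A'\cdot\{\Psi\}.
\end{equation}

Near a general point of $W'$, the map $e'$ is biholomorphic, and $h$ and $q'$
are submersions. There, for a semi-positive $(1,1)$-form $\gamma$, the density
of $\gamma\wedge\Psi$ is the product of a fixed positive continuous function
and the trace of $\gamma$ on the fibers of $q'$. Thus \eqref{curve} shows that
$e'_*v$ is null for $(f^*M_Z,A')$, for every local holomorphic vector field
$v$ tangent to the fibers of $q'$.

(iii) We choose such a $v$ with $dh(v)\ne0$. Then $df(e'_*v)$ is a non-zero
tangent vector of a curve of our family. As $\cG$ is purely transcendental,
these curves are not tangent to $\cG$ at a general point of $W$. Hence $e'_*v$
does not lie in $\cF=df^{-1}(\cG)$. Together with (i), we have $n-p+1$
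independent null vector fields on an open subset of $X'$. Propositions
\ref{descent}\,(3) and \ref{volume} now give
$$
 \vol(L+\ep A)\le\vol(f^*M_Z+\ep A')=O(\ep^{n-p+1}),
$$
in contradiction with \eqref{large}.
\end{proof}

\subsection{Numerical characterization of special manifolds}

\begin{proof}[Proof of Theorem \ref{main}]
We have already seen (1). Assertion (2) follows from Lemma \ref{dominate} and
Proposition \ref{positive}, since a pseudo-effective divisor has non-negative
degree on a covering family.

Let us prove (3). Let $\psi:Z\dashrightarrow Z_0$ be a good minimal model of
$(Z,\Delta)$. Then $Z_0$ is normal and projective, $\psi^{-1}$ contracts no
divisor, and $K_{Z_0}+\psi_*\Delta$ is semi-ample with the same Kodaira
dimension as $K_Z+\Delta$. The map $\psi^{-1}$ is an open immersion on a
Zariski open subset $U\subset Z_0$ whose complement has codimension at least
two.

Suppose that $K_Z+\Delta$ is not big. Then the fibration defined by
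$K_{Z_0}+\psi_*\Delta$ has fibers of positive dimension. A general complete
intersection curve in a general fiber is contained in $U$. The images of these
curves in $Z$ sweep out a dense subset, and $K_Z+\Delta$ has degree zero on
them. This contradicts (2). Hence $K_Z+\Delta$ is big, and $X$ is not special
by Corollary \ref{nonspecial}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{char}]
If $X$ is special, then (c) holds by Theorem \ref{main} and (GM$_n$).
Condition (c) implies (a) by \eqref{ndvol}, and it implies (b) by Lemma
\ref{sections}. Each of (a) and (b) gives $\kappa(L)\le p-1$. A Bogomolov
sheaf is pseudo-effective, so that each of them implies that $X$ is special.
\end{proof}

\begin{rem}
Assume (GM$_n$). We have shown that a sheaf $L\subset\Omega_X^p$ with
$\nd(L)=p\ge1$ yields a Bogomolov sheaf in some degree $z\ge p$. By \cite{C},
the largest degree of a Bogomolov sheaf on a non-special manifold is the
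dimension of its core. Hence this dimension is also the largest $p$ for which
$\Omega_X^p$ has a pseudo-effective invertible subsheaf of numerical dimension
$p$.
\end{rem}

\end{document}
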